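\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pop}{\mathrm{Pop}}
\newcommand{\Heavy}{\mathrm{Heavy}}
\newcommand{\Cand}{\mathrm{Cand}}

\title{A Direct Sum Theorem for Cell Probes,\\
with Optimal Bounds for Batched Predecessor Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We ask if a data structure can answer many queries together at a lower
cost per query than it pays for one. For predecessor search among $n$
keys of $w\geq 2\log n$ bits in linear space, we prove the following
about a batch of $B$ queries in the randomized cell-probe model:
\begin{itemize}
\item For $w=\log^{O(1)}n$ and $B\leq 2^{\log^{1-\eps}n}$, the batch
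takes $\Theta(B\log\log n)$ probes.
\item For $w\leq 2^{\log^{1/3}n}$ and $B=w^{O(1)}$, it is
asymptotically optimal to answer the queries one at a time.
\item Whenever $Bw=n^{o(1)}$, the cost per query is superconstant.
\end{itemize}
The bounds hold even if we only want the parity of the sum of the
answers. They extend the single-query bounds of P\u{a}tra\c{s}cu and
Thorup [STOC'06, SODA'07, FOCS'14]. They also give a tight lower bound
on the \emph{update} time for a dynamic order statistic that survives
query times as large as $2^{\log^{1-\eps}n}$.

Our main tool is a direct sum theorem for arbitrary static problems.
If $B$ independent instances share $S$ cells, and $B$ queries are
answered with $tB\leq S^{o(1/t)}$ probes, then one query can be answered
with $O(t)$ probes and $S^{1-\Omega(1/t)}$ words of advice. The same
holds when only the sum of the answers is computed.
\end{abstract}

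\section{Introduction}
Let $Y$ be a set of at most $n$ keys of $\ell$ bits, represented in
$S\geq n$ words of $w$ bits, where $w\geq\ell\geq\log n$. We are
interested in the following operation:
\begin{itemize}
\item predecessors$(x_1,\ldots,x_B)$ returns $\max\{y\in Y\mid y<x_i\}$
for each $i$.
\end{itemize}
We work in the cell-probe model \cite{Yao81}, which charges only for
memory accesses, so our lower bounds apply to the word RAM with any
instruction set.

The case $B=1$ is understood. After a long line of work
\cite{Ajt88,MNSW98,BF02,SV08}, P\u{a}tra\c{s}cu and Thorup found the
optimal static bounds \cite{PT06,PT07}, and their dynamic fusion nodes
gave the optimal randomized dynamic bounds \cite{PT14}. In particular,
for $\ell\geq2\log n$, $w=\log^{O(1)}n$ and linear space, the
$O(\log\log n)$ time of van Emde Boas \cite{vEB77} is best possible.

However, the fastest algorithms on integers get around these bounds by
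handling many keys at once. With $B=n$ we can sort, at an expected cost
per key of $O(\sqrt{\log\log n})$ \cite{HT02}, or $O(1)$ when
$w\geq\log^{2+\eps}n$ \cite{AHNR98}. Karpinski and Nekrich \cite{KN05}
showed that batches of only $O(\log\ell)$ queries can be answered in
constant time per query if we allow space $n^{\eps\log\ell}$. Even
mixing unrelated data can pay off, as shown recently for sorting in
external memory \cite{LLL26}. It is thus natural to ask if the
predecessor lower bounds are just an artifact of asking one query at a
time. Bender et al.~\cite{BFG14} proved lower bounds for batches in the
comparison, pointer machine and indexability models. In the cell-probe
model, we know of no earlier superconstant bound per query, even for
$\ell=O(\log n)$ and $B=\log\log n$.

We show that batching does not help over a wide range of parameters.
Write $\lg x=\max\{1,\log_2x\}$, and define
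\[
\alpha=\lg\frac{\ell-\log n}{a},\qquad
\beta=\lg\frac{\log n}{a},\qquad
\Phi(n,\ell,a)=\min\left\{\sqrt{\frac{\log n}{a}},\
\frac{\alpha}{\lg(\alpha/\beta)}\right\}.
\]
\begin{theorem}\label{thm:pred}
Suppose that a randomized data structure answers batches of $B$
predecessor queries with at most $tB$ probes in expectation, each answer
being correct with probability at least $3/4$. Then
\[1+t=\Omega(\Phi(n,\ell,a))\quad\text{where}\quad a=\log(BSw/n).\]
The same holds if it only returns the parity of the sum of the $B$
predecessors, correct with probability at least $3/4$.
\end{theorem}
With $a=\log w$, the second term of $\Phi$ is, up to a constant factor,
an upper bound for a single query in linear space \cite{PT06}. For
$S=O(n)$, this has the following consequences.
\begin{itemize}
\item If $B=w^{O(1)}$ and $w\leq2^{\log^{1/3}n}$, then $a=\Theta(\log w)$
and the second term is the minimum up to a constant factor. Hence
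answering the queries separately is optimal.
\item If $\ell\geq2\log n$, then $\alpha\geq\beta$, so
$1+t=\Omega(\lg(\log n/\log(Bw)))$. This is superconstant for
$Bw=n^{o(1)}$. For $w=\log^{O(1)}n$ and $B\leq2^{\log^{1-\eps}n}$, it
is a tight $\Omega(\log\log n)$.
\end{itemize}

The core of the proof has nothing to do with predecessors. It is a
direct sum theorem and XOR lemma for all static problems
(Theorem~\ref{thm:sum}). Suppose that a single query needs $t^*$ probes
even when $P\leq S$ bits of advice about the data can be read for free,
and that $w\geq\log S$. Then $B$ queries to independent instances
sharing the $S$ cells need $tB$ probes, where
\begin{equation}\label{eq:min}
1+t=\Omega\left(\min\left\{t^*,\ \frac{\log S}{\log(BSw/P)}\right\}\right).
\end{equation}
Some dependence on the space is unavoidable, as the structure of
\cite{KN05} illustrates. The second term has the same form as the
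highest static lower bounds known for explicit problems \cite{Lar12}.
Direct sum results were previously known for the \emph{space} of
predecessor search \cite{PT06}, and for specific dynamic problems such
as partial sums \cite{Yu16}.

The optimality in \cite{PT14} concerns the slowest operation, and the
authors point out that constant update time is not ruled out. Our XOR
lemma gives lower bounds on updates alone. Consider a dynamic set of red
and blue keys with the operations
\begin{itemize}
\item insert$(x,\chi)$ adds the key $x$ with color $\chi$.
\item delete$(x)$ removes the key $x$.
\item runs$()$ returns the number of maximal runs of equal color in the
sorted order.
\end{itemize}
One predecessor search per update suffices to maintain the answer. We
show that this cannot be avoided by postponing work to the queries. For
$\ell\geq2\log n$ and $w=\log^{O(1)}n$, the amortized update time is
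$\Theta(\log\log n)$ even if runs$()$ may take $2^{\log^{1-\eps}n}$
time.

We emphasize what is not proved here. Our bounds are trivial for
$B=n^{\Omega(1)}$, so they do not decide if sorting takes linear time.
Nor do they settle the question of constant-time updates for plain
predecessor search, where a data structure may keep $n^{\Omega(1)}$ keys
waiting in buffers. Finally, for very long words, we only get the square
root of the fusion tree bound $\log n/\log w$.

\paragraph{Contents and techniques}
Section~\ref{sec:prelim} fixes the model and explains why the earlier
methods do not handle batches. Section~\ref{sec:sum} proves the direct
sum theorem, which is our main technical contribution. We answer one
query by simulating a batch, but we never commit to the other $B-1$
queries. Instead, we keep a distribution over them and steer it so that
almost all probes land in small random sets of cells published in
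advance. A probe that cannot be steered reveals much about our own
query, and there is only room for $O(t)$ such probes per query. In
Section~\ref{sec:advice} we adapt the method of \cite{PT06,PT07} to get
the single-query bound with advice that we need. Section~\ref{sec:batch}
combines the two, and Section~\ref{sec:dyn} treats dynamic sets.

\section{Notation and review of previous techniques}\label{sec:prelim}
Logarithms are in base $2$, and $[m]=\{0,\ldots,m-1\}$.

\paragraph{Schemes with advice}
A \emph{problem} is a function $f(D,x)$ with values in a finite abelian
group, together with a distribution on finitely many pairs $(D,x)$ of
data and query. The query may be correlated with the data. A
\emph{scheme} has a public random string, independent of $(D,x)$. From
$D$ and this string it builds $S$ cells of $w$ bits, and $P$ bits of
\emph{advice}. The query algorithm gets $x$, the string, and the advice
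for free, and pays for each cell it probes. Any further coins it needs
can be taken from the string. The error probability is over $(D,x)$ and
the string.

\paragraph{Batch schemes}
A \emph{batch scheme} gets $B$ independent pairs $(D_i,x_i)$. It builds
$S$ cells from $(D_1,\ldots,D_B)$ and the string, and has no advice. Its
query algorithm sees all of $X=(x_1,\ldots,x_B)$ before the first probe.
We say that it has error $\eps$ in either of two cases:
\begin{itemize}
\item It outputs $B$ values, and on average over $i$, the $i$th differs
from $f(D_i,x_i)$ with probability at most $\eps$.
\item It outputs one value, which differs from $\sum_if(D_i,x_i)$ with
probability at most $\eps$.
\end{itemize}

\paragraph{Information}
We use three standard facts about mutual information. By distance we
always mean total variation distance.
\begin{itemize}
\item[(I1)] If $U_1,\ldots,U_B$ are independent, then
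$\sum_iI(U_i;W)\leq I(U_1,\ldots,U_B;W)$.
\item[(I2)] If an event has probability $p$ under the joint distribution
of $(U,W)$, and at most $p'$ under the product of the marginals, then
$I(U;W)\geq p\log(1/p')-1$.
\item[(I3)] The distance between these two distributions is at most
$\sqrt{I(U;W)}$.
\end{itemize}

\paragraph{Probe elimination}
The known predecessor bounds remove the first probe of the query
algorithm again and again, shortening the keys each time
\cite{MNSW98,SV08,PT06}. A batch algorithm makes $tB$ adaptive probes,
far more than can be removed in this way. The direct sum argument of
\cite{PT06} does involve many queries, but they belong to a single-query
algorithm and advance in lockstep. A batch algorithm may finish one
query before it starts the next, and every address may depend on all
the queries.

\paragraph{Cell sampling}
Cell sampling \cite{PTW10,Lar12} considers the queries whose probes all
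fall in a random set of cells. This copes well with batches, but it
ignores adaptivity. It cannot give a superconstant bound for predecessor
search, where two adjacent entries of a sorted array certify the answer.
We shall use a fresh sample for every probe, with the true address
hidden inside it. Hiding a set in a random set is also the idea behind
proofs of the spread lemma \cite{ALWZ21,MNSZ22}. The overall plan of
embedding one input among many, and simulating the uninformative steps
with shared randomness, comes from direct sum theorems in communication
complexity \cite{BBCR13}.

\section{The direct sum theorem}\label{sec:sum}
\begin{theorem}\label{thm:sum}
For every $\delta\in(0,1)$ there is a constant $C$ such that the
following holds. Suppose that a problem has a batch scheme with $S$
cells, error $\eps$, and at most $T=tB$ probes, where $t\geq1$ and
$CT\leq S^{1/(Ct)}$. Then it has a scheme for one instance with $S$
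cells, error $\eps+\delta$, at most $Ct$ probes, and at most
$wS^{1-1/(Ct)}$ bits of advice.
\end{theorem}
To get \eqref{eq:min}, note that if $Ct\leq\log S/\log(BSw/P)$, then
$S^{1/(Ct)}\geq BSw/P\geq CT$ and the advice has at most $P$ bits.

For the proof, we set
\[Q=S^{1/(Ct)},\qquad q=\lceil Q^2\rceil,\qquad\theta=Q^{-6},\qquad
m=\lceil20t/\delta\rceil.\]
We take $C$ large enough that $m\leq Ct/100$. We then have
\begin{equation}\label{eq:par}
T\leq Q/C,\qquad q\leq Q^3,\qquad Q^m\leq S^{1/100},\qquad\log S\geq C.
\end{equation}
We pad the batch algorithm so that it always makes exactly $T$ probes.

\subsection{Hiding the probes in lists}\label{sec:lists}
In this subsection and the next, we fix the random string and all the
data $D_1,\ldots,D_B$, and all probabilities are conditioned on them.
The queries $x_1,\ldots,x_B$ are still independent. The address
$A_\tau$ probed in step $\tau=1,\ldots,T$ is a function of $X$.

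\paragraph{Lists and popular cells}
Let $\nu$ be the distribution of a set containing each cell
independently with probability $1/q$. We define a \emph{list} $Z_\tau$
for each step in turn. The \emph{popular} cells of step $\tau$ are
\[\Pop_\tau=\{c\mid\Pr[A_\tau=c\mid Z_1,\ldots,Z_{\tau-1}]\geq S^{-1/2}\}.\]
There are at most $S^{1/2}$ of them, and they are determined by the
earlier lists. For a sequence of lists of probability zero, we let
$\Pop_\tau=\emptyset$. To get $Z_\tau$, we draw a fresh set from $\nu$,
and add $A_\tau$ to it unless $A_\tau$ is popular.

A set drawn from $\nu$ with a given cell $c$ added has density
$q\cdot[c\in Z]$ relative to $\nu$. Thus, for every value of $X$, the
sequence of lists has density at most $q^T$ relative to $\nu^T$.
Therefore
\begin{equation}\label{eq:leak}
I(X;Z_1,\ldots,Z_T)\leq T\log q.
\end{equation}

\paragraph{The view of a query}
Fix an index $i$. We give each step a \emph{mark} $e_\tau$, which is a
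cell or $\bot$. The \emph{view} of query $i$ after step $\tau$ is
\[V_\tau=(x_i,Z_1,e_1,\ldots,Z_\tau,e_\tau).\]
The \emph{heavy} cells of step $\tau$ are
\[\Heavy_\tau=\{c\notin\Pop_\tau\mid\Pr[A_\tau=c\mid V_{\tau-1}]\geq\theta\}.\]
There are at most $1/\theta$ of them. If $A_\tau$ is heavy, we set
$e_\tau=A_\tau$ and say that the step is \emph{charged} to $i$.
Otherwise $e_\tau=\bot$. Cells that are neither popular nor heavy are
\emph{light}. Note that the lists are common to all queries, while the
marks depend on $i$.

\subsection{Few steps are charged to a typical query}
One step may be charged to many queries, so the next lemma does not
follow from simple counting.
\begin{lemma}\label{lem:charge}
Let $p_i$ be the probability that at least $m$ steps are charged to $i$.
Then $\frac1B\sum_ip_i\leq\delta/2$.
\end{lemma}
\begin{proof}
Let $\Sigma$ contain each step with probability $1/m$, independently of
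everything else. Let $W$ consist of all the lists, the set $\Sigma$, and
the exact addresses $A_\tau$ for $\tau\in\Sigma$. By (I1) and
\eqref{eq:leak},
\begin{equation}\label{eq:upper}
\sum_iI(x_i;W)\leq I(X;W)\leq T\log q+(T/m)\log S.
\end{equation}
We will show that $W$ says much about $x_i$ if $p_i$ is large.

Fix $i$. For a query value $x$ and lists $Z_{<\tau}$, consider all views
$V_{\tau-1}$ of positive probability that consist of $x$, these lists,
and marks of which fewer than $m$ differ from $\bot$. Let
$\Cand_\tau(x,Z_{<\tau})$ be the union of their sets $\Heavy_\tau$. Such
a view is specified by choosing the charged steps one by one, each with
a heavy cell, in at most $T/\theta$ ways each time. Hence
\[|\Cand_\tau(x,Z_{<\tau})|\leq\frac1\theta\sum_{j<m}(T/\theta)^j
\leq\frac2T(T/\theta)^m\leq\frac2T\,Q^{7m}.\]
No cell in $\Cand_\tau(x,Z_{<\tau})$ is popular in step $\tau$.

Say that $x$ \emph{matches} $W$ if $A_\tau\in\Cand_\tau(x,Z_{<\tau})$
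for some $\tau\in\Sigma$. Suppose first that $x$ is independent of $W$.
Given $x$ and $Z_{<\tau}$, each candidate equals $A_\tau$ with
probability less than $S^{-1/2}$. Summing over all steps, the
probability of a match is at most $2Q^{7m}S^{-1/2}\leq S^{-1/4}$ by
\eqref{eq:par}.

Now let $x=x_i$. In each of the first $m$ steps charged to $i$, the
address is a candidate. If there are $m$ such steps, then $\Sigma$
contains one of them with probability $1-(1-1/m)^m>1/2$. So $x_i$
matches $W$ with probability at least $p_i/2$, and (I2) gives
\[I(x_i;W)\geq\tfrac18\,p_i\log S-1.\]
Combining this with \eqref{eq:upper} and \eqref{eq:par}, we get
\[\frac1B\sum_ip_i\leq\frac8{\log S}+\frac{8t\log q}{\log S}+\frac{8t}m
\leq\frac{32}C+\frac{2\delta}5\leq\frac\delta2.\qedhere\]
\end{proof}

\subsection{Answering a single query}
Let $\eps_i$ be the error probability of the $i$th output of the batch
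scheme, or of its only output if it computes the sum.
Lemma~\ref{lem:charge} holds for every fixing of the data and the
string. Averaging over these, we can choose an index $i$ with
$\eps_i+\E[p_i]\leq\eps+\delta/2$. Our single instance plays the role of
$(D_i,x_i)$.

\paragraph{The representation}
The public string contains the string of the batch scheme, independent
data $D_j$ for all $j\neq i$, and independent uniformly random functions
$g_1,\ldots,g_T:[S]\to[q]$. The $S$ cells are those built by the batch
scheme. The advice has two parts:
\begin{itemize}
\item For each $\tau$, the contents of the cells in $g_\tau^{-1}(0)$.
\item For each $u\in[q]^T$ with at most $m$ nonzero entries and each
$\tau$, the addresses and contents of the cells that are popular in step
$\tau$ when the earlier lists are
$g_1^{-1}(u_1),\ldots,g_{\tau-1}^{-1}(u_{\tau-1})$.
\end{itemize}
The first part has expected size $TS/q\leq S/(CQ)$ words. If it exceeds
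$S/(2Q)$ words, which happens with probability at most $2/C$, the scheme
gives up. For the second part, there are at most
$(1+Tq)^m\leq Q^{4m}$ vectors $u$. It thus describes at most
$Q^{4m}TS^{1/2}\leq S^{0.55}$ cells, and takes fewer than $wS/(2Q)$
bits. In total, we have at most $wS/Q$ bits, as required.

\paragraph{The query algorithm}
We generate a view, starting from $V_0=(x_i)$. In step $\tau$ we do as
follows.
\begin{itemize}
\item Draw a cell $c$ from the distribution of $A_\tau$ given
$V_{\tau-1}$.
\item If $c$ is heavy, probe it, and set $e_\tau=c$ and
$u_\tau=g_\tau(c)$.
\item Otherwise discard $c$, and set $e_\tau=\bot$ and $u_\tau=0$.
\item Set $Z_\tau=g_\tau^{-1}(u_\tau)$.
\end{itemize}
We give up rather than make more than $m$ probes, and also if the view
has probability zero in the experiment of Section~\ref{sec:lists}. After
step $T$, we draw the other queries $y=(x_j)_{j\neq i}$ from their
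distribution given $V_T$, and run the batch algorithm on $(x_i,y)$. We
return its $i$th output. If it outputs the sum, we instead subtract the
values $f(D_j,x_j)$ for $j\neq i$, which we know.

The distributions used here are conditioned on all the data, including
the unknown $D_i$. We must check that they can be computed anyway.
\begin{lemma}\label{lem:compute}
After step $\tau$, the query algorithm can compute the distribution of
$y$ given $V_\tau$. For each $y$ in its support, it knows the contents
of the first $\tau$ cells probed by the batch algorithm on $(x_i,y)$.
\end{lemma}
\begin{proof}
For $\tau=0$, the distribution of $y$ depends only on the public data
$D_j$, $j\neq i$. Assume the claim for $\tau-1$. Then we can compute
$A_\tau$ for each $y$ in the support, and hence the distribution of
$A_\tau$. The set $\Pop_\tau$ is in the advice, so we also get
$\Heavy_\tau$. By Bayes' rule, conditioning on $(Z_\tau,e_\tau)$
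multiplies the probability of $y$ by a common constant times the
following factor. If $e_\tau=c$, the factor is $1$ when $A_\tau=c$, and
$0$ otherwise. If $e_\tau=\bot$, it is $1$ when $A_\tau$ is popular,
$q$ when $A_\tau$ is light and belongs to $Z_\tau$, and $0$ otherwise.
Whenever the factor is nonzero, the cell $A_\tau$ has just been probed,
or is popular, or belongs to $g_\tau^{-1}(0)$. In all three cases we
know its contents.
\end{proof}

\begin{lemma}\label{lem:close}
Fix the data and the string of the batch scheme, and ignore the limits
on the probes and the advice. Then the generated view is within distance
$1/C$ of the true view $V_T$.
\end{lemma}
\begin{proof}
Suppose that the two views agree up to step $\tau-1$, and let $b(c)$ be
the probability that $A_\tau=c$ given this view. The function $g_\tau$
has not been used yet. For a heavy $c$, both processes produce the mark
$c$ with probability $b(c)$. The lists then have the same distribution,
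for $g_\tau^{-1}(g_\tau(c))$ contains $c$, and each other cell
independently with probability $1/q$.

It remains to compare the outcomes $(Z,\bot)$. In the true process,
their density relative to $\nu$ is
\[F(Z)=\sum_{c\text{ popular}}b(c)+q\sum_{c\text{ light}}b(c)\,[c\in Z].\]
In the generated process, it is the constant $\E_\nu F$. Since
$b(c)<\theta$ for light $c$, the variance of $F$ is at most
$q\sum_{c\text{ light}}b(c)^2\leq q\theta$. Hence
$\E_\nu|F-\E_\nu F|\leq\sqrt{q\theta}$, and we can couple the processes
so that they separate in step $\tau$ with at most this probability. Over
all steps, this adds up to $T\sqrt{q\theta}\leq TQ^{-3/2}\leq1/C$.
\end{proof}

If $y$ is drawn given the true view, then $(x_i,y)$ has the same
distribution as $X$, so the answer is wrong with probability $\eps_i$.
Adding the probabilities of too many probes, of a failed coupling, and
of too much advice, our error is at most
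\[\eps_i+\E[p_i]+1/C+2/C\leq\eps+\delta.\]
We make at most $m\leq Ct$ probes. This completes the proof of
Theorem~\ref{thm:sum}.

\section{Predecessor search with advice}\label{sec:advice}
We now need a single-query bound that tolerates both constant error and
a great deal of advice. The hard distribution and the plan of the proof
are those of P\u{a}tra\c{s}cu and Thorup \cite{PT06,PT07}, with message
compression in the style of \cite{CR04}. We give a full proof of the
version that we use.

\subsection{Random tries}
Fix positive integers $k$, $h$, and $d_0,\ldots,d_{k-1}$. Let
$\ell_k=0$ and $\ell_j=h(d_j+\ell_{j+1})$. We view an $\ell_j$-bit
string as $h$ \emph{segments} of equal length.

A \emph{level $k$ trie} is a leaf with a uniformly random color in
$\{0,1\}$. Its only query is the empty string, and the answer is the
color. For $j<k$, a \emph{level $j$ trie} consists of
\begin{itemize}
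\item a uniformly random position $p\in\{1,\ldots,h\}$,
\item a uniformly random string $\sigma$ of $p-1$ segments, and
\item an independent level $j+1$ trie for each $z\in\{0,1\}^{d_j}$.
\end{itemize}
To draw a query, we pick $z$ uniformly and draw a query $y'$ for child
$z$. The query $y$ consists of $\sigma$, the segment $zy'$, and $h-p$
uniformly random segments. Its answer is the answer to $y'$.

Unfolding the recursion, each leaf has a string
$\sigma_jz_j\cdots\sigma_{k-1}z_{k-1}$, and no such string is a prefix
of another. A query is the string of a random leaf followed by random
bits, and it asks for the color of that leaf. Induction from level $k$
gives the following.
\begin{observation}\label{obs:uniform}
Over a random level $j<k$ trie and a random query, the query $y$, the
position $p$, and the answer are independent and uniformly distributed.
\end{observation}
In the problem $\Pi_j(K)$, the data is $K$ independent level $j$ tries.
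The query is a uniformly random $v\in[K]$ together with a random query
$y$ for trie $v$.

\subsection{Eliminating a probe}
\begin{lemma}\label{lem:elim}
Let $j<k$, $K\leq S$, $0<\eta<1$, and $\Lambda=2^8(2S/K)^{8/h}$. Suppose
that $\Pi_j(K)$ has a scheme with $S$ cells, at most $\eta^2K$ bits of
advice, and error $\eps$, making at most $m$ probes and $\bar t$ in
expectation. Then $\Pi_{j+1}(2^{d_j}K)$ has a scheme with $S$ cells, at
most $3K\Lambda w/\eta^3$ bits of advice, and error $\eps+2\eta$, making
at most $m$ probes and at most $\bar t-7/8+2\eps+(m+3)\eta$ in
expectation.
\end{lemma}
\begin{proof}
For a given random string, advice, and $v$, let $A=A(y)$ be the first
cell probed by the given scheme, or $\bot$ if it makes no probe. For
$r=0,\ldots,h$, let $b_r(c)$ be the probability that $A=c$ when we keep
the first $r$ segments of $y$ and redraw the others uniformly. With $p$
the position of trie $v$, we call a cell $c$ \emph{good} if
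\begin{equation}\label{eq:good}
b_p(c)\leq\Lambda\,(K/S+b_{p-1}(c)).
\end{equation}

\paragraph{The first probe is often good.}
By (I1), given the random string, the advice has on average at most
$\eta^2$ bits of information about trie $v$. By (I3), we therefore
change probabilities by at most $\eta$ if we replace trie $v$ by an
independent one, keeping the advice, before drawing the query. In this
idealized experiment, Observation~\ref{obs:uniform} applies for every
fixed string, advice, and $v$.

Let $f_r=K/S+b_r(A)$, treating $\bot$ as one more address. Then
$f_h/f_0\leq2S/K$. Given the first $r$ segments, $A$ has distribution
$b_r$, so $\E[b_{r-1}(A)/b_r(A)]\leq1$. Writing $x_+=\max\{x,0\}$, we
have $(\log(f_{r-1}/f_r))_+\leq b_{r-1}(A)/b_r(A)$. So each decrease of
$\log f_r$ has expectation at most $1$, and the increases satisfy
\[\sum_{r=1}^h\E\,(\log(f_r/f_{r-1}))_+\leq\log(2S/K)+h=(h/8)\log\Lambda.\]
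If \eqref{eq:good} fails for $c=A$, then $f_p/f_{p-1}>\Lambda$. As $p$
is uniform and independent of $y$, this has probability at most $1/8$.
Moreover, when $A=\bot$, the output is wrong with probability $1/2$, so
$\Pr[A=\bot]\leq2(\eps+\eta)$. Back in the real experiment, we conclude
that
\begin{equation}\label{eq:often}
\Pr[A\text{ is a good cell}]\geq7/8-2\eps-3\eta.
\end{equation}

\paragraph{The new scheme.}
Given $2^{d_j}K$ tries of level $j+1$, we make them the children of $K$
tries of level $j$, taking the positions $p_v$ and strings $\sigma_v$
from the public string. We build the cells and advice of the given
scheme. A new query determines $v$ and the first $p=p_v$ segments of an
old query with the same answer. We are free to choose the remaining
segments.

Let $b^v$ be the distribution $b_{p_v-1}$ for trie $v$. It is determined
by $\sigma_v$, the old advice, and the random string, so the query
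algorithm knows it for every $v$. Using new public coins, we include
each cell $c$ in a set $Z$ independently with probability
\[\pi(c)=\min\Bigl\{1,\ \frac\Lambda{\eta^2}\Bigl(\frac KS+\sum_vb^v(c)\Bigr)\Bigr\}.\]
We add the contents of $Z$ to the advice. We have
$\E|Z|\leq2K\Lambda/\eta^2$, and we give up without probing if
$|Z|>2K\Lambda/\eta^3$. This has probability at most $\eta$, and it
gives the stated bound on the advice.

To answer a query, we first choose $A$. Let $\gamma$ be the total
$b_p$-probability of the good cells. For good $c$, let
$\hat b(c)=b_p(c)[c\in Z]/\pi(c)$, and let $\hat\gamma$ be the sum of
these weights. With probability $1-\gamma$, we draw $A$ from $b_p$
conditioned on not being a good cell. With probability $\gamma$, we draw
it from $\hat b/\hat\gamma$, giving up if $\hat\gamma=0$. We then draw
the remaining segments uniformly, conditioned on this value of $A$, and
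run the old query algorithm. If $A$ is good, it lies in $Z$, and we save
the first probe.

We have $\E\,\hat b(c)=b_p(c)$ for good $c$. By \eqref{eq:good}, a good
cell has $\pi(c)=1$ or $b_p(c)/\pi(c)\leq\eta^2$. Hence $\hat\gamma$ has
mean $\gamma$ and variance at most $\eta^2$. Rescaling $\hat b$ to total
weight $\gamma$ changes it by $|\hat\gamma-\gamma|$ in the $1$-norm.
Averaged over $Z$, the old query is therefore within distance
$\E|\hat\gamma-\gamma|\leq\eta$ of its correct distribution. The old
algorithm does not look at $Z$, so our error is at most $\eps+2\eta$.
Likewise, our expected number of probes is at most
$\bar t-\Pr[A\text{ is a good cell}]+m\eta$, and \eqref{eq:often}
finishes the proof.
\end{proof}

\begin{lemma}\label{lem:single}
Let $\eta=1/(100k)$. Suppose that for all $j<k$, we have
$K_{j+1}=2^{d_j}K_j\leq S$ and
\begin{equation}\label{eq:degree}
2^{d_j}\geq3\cdot2^8\,(2S/K_j)^{8/h}\,w/\eta^5.
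\end{equation}
Then a scheme for $\Pi_0(K_0)$ with $S$ cells, at most $\eta^2K_0$ bits
of advice, and error $1/3$ makes at least $k/10$ probes in the worst
case.
\end{lemma}
\begin{proof}
Suppose it makes at most $m<k/10$ probes. We apply
Lemma~\ref{lem:elim} for $j=0,\ldots,k-1$. By \eqref{eq:degree}, the
advice at level $j$ has at most $\eta^2K_j$ bits. The error stays below
$1/3+2k\eta<0.36$, and $(m+3)\eta\leq0.04$. Each application thus lowers
the expected number of probes by at least $7/8-0.72-0.04>1/10$. In the
end it is negative, a contradiction.
\end{proof}

\section{Batched predecessor search}\label{sec:batch}
We now prove Theorem~\ref{thm:pred}, with $a=\log(BSw/n)$ and
$\alpha,\beta$ as in the introduction.

\paragraph{Parameters}
For a sufficiently small constant $\kappa>0$, we set
\[h=32+\lceil(\alpha/\beta)^2\rceil,\qquad
k=\bigl\lfloor\kappa\min\{2^{\beta/2},\ \alpha/\log h\}\bigr\rfloor.\]
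Then $1+k=\Omega(\Phi(n,\ell,a))$, so we can assume $k\geq1$. It follows
that $\alpha$ and $\beta$ are large, that $a2^\alpha=\ell-\log n$ and
$a2^\beta=\log n$, and that $k\leq w$ and $B\leq n/4$.

Let $K_k$ be the largest power of two not exceeding $n/(4B)$. Going from
$j=k-1$ down to $0$, and writing $s_j=\log(S/K_j)$, we define
\[d_j=\lceil16s_{j+1}/h+4c_0a\rceil,\qquad K_j=K_{j+1}/2^{d_j}.\]
Here $c_0\geq1$ is an absolute constant such that
$3\cdot2^9w(100k)^5\leq2^{c_0a}$, which exists since $k\leq w\leq2^a$.
We have $8s_j/h=8s_{j+1}/h+8d_j/h\leq3d_j/4$ and $c_0a\leq d_j/4$, so
\eqref{eq:degree} holds. Since $s_k\leq a+3$ and
$s_j\leq(1+16/h)s_{j+1}+O(a)$, we get
\[s_0=O(ake^{16k/h})\qquad\text{and}\qquad
\ell_0\leq h^ks_0=O(ah^{2k}).\]
We claim that
\begin{equation}\label{eq:fits}
ks_0\leq\log n\qquad\text{and}\qquad\ell_0+2\leq\ell-\log n.
\end{equation}
The second inequality holds because $h^{2k}\leq2^{2\kappa\alpha}$ and
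$\alpha\geq1/\kappa$. For the first, it suffices to show
$k^2e^{16k/h}=O(\kappa^22^\beta)$. If $\alpha\geq\beta^2$, then
$k/h\leq\kappa\beta^2/\alpha\leq\kappa$, and $k^2\leq\kappa^22^\beta$.
If $\alpha<\beta^2$, then $k\leq\kappa\beta^2$ and
$k/h\leq\kappa\beta$, so
$k^2e^{16k/h}\leq\kappa^2\beta^4e^{16\kappa\beta}=O(\kappa^22^\beta)$.
This proves \eqref{eq:fits}. In particular, $K_0=S/2^{s_0}$ is at least
$1$, and it is a power of two.

\begin{lemma}\label{lem:batch}
With these parameters, a batch scheme for $B$ instances of $\Pi_0(K_0)$
with $S$ cells, error $1/4$, and at most $tB$ probes in expectation has
$1+t=\Omega(k)$.
\end{lemma}
\begin{proof}
Let $t'=\max\{1,\lceil40t\rceil\}$. Stopping after $t'B$ probes adds at
most $1/40$ to the error. Let $C$ be the constant of
Theorem~\ref{thm:sum} for $\delta=1/20$, and suppose that $Ct'<k/10$. By
\eqref{eq:fits},
\[Q=S^{1/(Ct')}\geq n^{10/k}\geq2^{10s_0}.\]
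As $s_0\geq4c_0a$, we have $Q\geq wB\geq Ct'B$, so the theorem applies.
It gives a scheme for $\Pi_0(K_0)$ with fewer than $k/10$ probes and
error at most $1/4+1/40+1/20<1/3$. Its advice has at most
$wS/Q\leq K_0/(100k)^2$ bits. This contradicts Lemma~\ref{lem:single}.
\end{proof}

\paragraph{The key set}
It remains to store the $B$ instances in one set $Y$. We write the index
$i$ of an instance and the index $v$ of a trie as a prefix
$\langle i,v\rangle$ of $\lceil\log B\rceil+\log K_0\leq\log n$ bits.
For a leaf of this trie with string $\lambda$ and color $\chi$, we put
two keys in $Y$:
\[\langle i,v\rangle\ \lambda\,0\cdots0\ \ 0\chi\qquad\text{and}\qquad
\langle i,v\rangle\ \lambda\,1\cdots1\ \ 11,\]
where $\lambda$ is padded to $\ell_0$ bits. The query $(v,y)$ to
instance $i$ becomes the key $\langle i,v\rangle\,y\,10$. By
\eqref{eq:fits} these keys have at most $\ell$ bits, and
$|Y|=2BK_k\leq n/2$.

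The two keys of a leaf are adjacent in $Y$, and every query for that
leaf lies strictly between them. The last bit of its predecessor is thus
the color of the leaf. A data structure as in Theorem~\ref{thm:pred} is
therefore a batch scheme as in Lemma~\ref{lem:batch}, and the theorem
follows. Note that the $B$ queries even arrive in sorted order.

\section{Dynamic sets}\label{sec:dyn}
We now consider always-correct randomized data structures with $w$-bit
addresses and no bound on the space. All state is kept in memory. Time
bounds are expected, and amortized over sequences that start from the
empty set and keep at most $n$ keys.
\begin{theorem}\label{thm:dyn}
\begin{enumerate}
\item[(a)] Suppose that a dynamic predecessor structure receives its
operations in blocks of $B$, and sees a whole block before processing
it. If it takes time $t$ per operation, then
$1+t=\Omega(\Phi(n,\ell,\log(Bw)))$.
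\item[(b)] Suppose that a data structure supports \textup{insert} and
\textup{delete} in time $t$, and \textup{runs} in time $t_q\geq1$. Then
$1+t=\Omega(\Phi(n,\ell,\log(t_qw)))$.
\end{enumerate}
\end{theorem}
\begin{proof}
In (b), let $B=\lceil t_q\rceil$. In both parts we can assume
$t\leq\log n$. We use the parameters and the set $Y$ of
Section~\ref{sec:batch} with $S=\Theta(n\log n)$, so that
$a=\Theta(\log(Bw))$. We insert $Y$, and then perform
$\lceil n/B\rceil$ \emph{rounds}, each with a fresh random query key for
each of the $B$ instances.

In (a), a round is a block of predecessor queries for these keys. (We
fill up the last block of insertions with arbitrary queries.) In (b),
both keys of a leaf are blue if its color is $1$, and red otherwise. A
round calls runs$()$, inserts the $B$ query keys in red, calls runs$()$
again, and deletes the $B$ keys. These keys belong to different leaves.
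Each adds two runs if its leaf is blue, and none otherwise. Half the
difference between the two answers, taken modulo $2$, is thus the XOR of
the $B$ colors.

The whole sequence has expected cost $O((1+t)n)$, so a uniformly random
round has expected cost $O((1+t)B)$. We turn this round into a batch
scheme. The public string contains the coins of the data structure, the
number of the round, and the random choices made when drawing the
queries of the earlier rounds. The memory at the start of the round is
then a function of the tries and the string. By Markov's inequality,
with probability at least $3/4$, only $O(n\log n)$ cells have been
written. In that case we store them in a perfect hash table of $S$ cells
\cite{FKS84}, and otherwise we give up. The batch algorithm simulates
the round with $O(1)$ probes per memory access, and remembers its own
writes. It has error at most $1/4$, so Lemma~\ref{lem:batch} applies.
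\end{proof}

For a matching upper bound in (b), we keep the keys in a sorted linked
list, locate each updated key with the dynamic predecessor structure of
\cite{PT14}, and adjust a counter by looking at the two neighbors. Then
runs$()$ takes constant time. Thus, for $\ell\geq2\log n$, both parts of
Theorem~\ref{thm:dyn} are tight when $w\leq2^{\log^{1/3}n}$ and $B$ or
$t_q$ is $w^{O(1)}$. For $w=\log^{O(1)}n$, they are tight at
$\Theta(\log\log n)$ for $B$ or $t_q$ up to $2^{\log^{1-\eps}n}$.

\end{document}
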